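\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Localization at Upper Band Edges]{Localization at Upper Band Edges for Schr\"odinger Operators with Sign-Changing Random Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Anderson localization at the upper edge of every spectral band for alloy-type Schr\"odinger operators on $\R^d$, $d\geq2$, whose single-site potential changes sign but has one sign near the boundary of its support. The disorder is arbitrary, and nothing is assumed about the Floquet eigenvalues or about the configurations that produce the edge. The same conclusion follows for a generic continuous single-site potential. The main step is a superpolynomial bound on the integrated density of states.
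\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Band-edge localization is well understood for random operators that depend monotonically on the random variables. Much less is known without monotonicity. We study the alloy-type operator
\begin{equation}\label{model}
H_\omega=H_0+\sum_{j\in\Z^d}\omega_ju_j,\qquad H_0=-\Delta+V_0,\qquad u_j=u(\cdot-j),
\end{equation}
on $L^2(\R^d)$ when $u$ takes both signs. Let $\Sigma$ be its almost sure spectrum and $\mathcal N$ its integrated density of states (IDS). We call $E_*\in\Sigma$ an \emph{upper edge} if $(E_*,E_*+3g)\cap\Sigma=\emptyset$ for some $g>0$. We ask whether the spectrum near such an edge is localized at every strength of the disorder.

Upper edges present a particular difficulty. The ground state energy is concave in $\omega$, so the bottom of $\Sigma$ is produced by extreme values of the couplings. At an upper edge, the infinitely many bands above the gap push the eigenvalues \emph{away} from the gap at second order. The optimal couplings may then lie inside their range, and the edge need not move when the disorder is increased. Section \ref{examples} gives examples.

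For $u\geq0$, localization at internal edges was proved in \cite{BCH,KSS} for distributions with thin tails. It was then derived from internal Lifshitz tails \cite{K2} in \cite{KW,V}. Seelmann and T\"aufer \cite{ST} removed the remaining hypotheses on the edge by using quantitative unique continuation.

For sign-changing $u$, Wegner estimates outside $\sigma(H_0)$ are due to Klopp \cite{K1} and to Hislop and Klopp \cite{HK}. In internal gaps they require weak disorder. Edge localization is known at weak disorder when a first-order term does not vanish \cite{K3}, and when the negative part of $u$ is small \cite{KV,LPTV}. Klopp and Nakamura \cite{KN1,KN2} treat arbitrary disorder at the bottom of the spectrum for reflection symmetric potentials. On the lattice, Elgart, Tautenhahn and Veseli\'c \cite{ETV} consider $u$ of one sign at the boundary of its support, and obtain localization at those edges where Lifshitz tails are assumed to hold. We know of no result on internal edges of \eqref{model}, for $d\geq2$ and sign-changing $u$, outside perturbative regimes.

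Our starting point is the work of Ghribi, Hislop and Klopp \cite{GHK} on weak random vector potentials. They use periodic approximations, which preserve the gap, and obtain the initial estimate from the smallness of the IDS. In their Feshbach reduction, the far side of the gap enters only through a remainder that is quadratic in the coupling. A similar quadratic remainder appears in the inequality \eqref{wall} below, with no small parameter. It holds around an \emph{arbitrary} configuration instead of around $H_0$, which is possible because all configurations share the gap of $\Sigma$. A counting argument then replaces the definiteness condition on the first-order term assumed in \cite{GHK}.

Our hypotheses are as follows.
\begin{enumerate}
\item[(H1)] $d\geq2$, and $V_0$ is real, bounded and $\Z^d$-periodic.
\item[(H2)] $u$ is real, bounded and compactly supported. There are nonempty bounded open sets $\Omega_0\Subset\Omega_1$ and $c>0$ such that, almost everywhere,
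\[
u\neq0\ \text{ in }\Omega_0,\qquad u\geq c\ \text{ in }\Omega_1\setminus\Omega_0,\qquad u\geq0\ \text{ outside }\Omega_1 .
\]
\item[(H3)] The $\omega_j$ are independent with a common law $\mu$. This law has a bounded, compactly supported density, which is bounded below by a positive constant on some interval.
\end{enumerate}
In $\Omega_0$ the size and the sign pattern of $u$ are arbitrary. The overall sign in (H2) is a convention, and the supports of the $u_j$ may or may not overlap.

We say that $H_\omega$ is \emph{localized at} $E_*$ if for every $m>0$ there is an open interval $I\ni E_*$ in which the spectrum is almost surely pure point, with exponentially decaying eigenfunctions, and
\[
\E\Big\{\sup_{t>0}\big\|\,|x|^me^{-itH_\omega}1_I(H_\omega)1_K\big\|\Big\}<\infty\qquad\text{for all compact }K .
\]

\begin{thm}\label{main}
Assume (H1)--(H3), and let $E_*$ be any upper edge of $\Sigma$. Then $H_\omega$ is localized at $E_*$. Moreover, for every $\beta<3d/4$ and all small $\eps>0$,
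\begin{equation}\label{ids}
\mathcal N(E_*)-\mathcal N(E_*-\eps)\leq\exp\big(-|\log\eps|^\beta\big).
\end{equation}
\end{thm}

\begin{thm}\label{generic}
Assume (H1) and (H3). Let $\mathcal B$ be an open ball, and let $C_0(\mathcal B)$ be the Banach space of real continuous functions vanishing outside $\mathcal B$. For all $u$ in a dense $G_\delta$ subset of $C_0(\mathcal B)$, the operator $H_\omega$ is localized at every upper edge of $\Sigma$.
\end{thm}

The proofs do not use on which side of $E_*$ the gap lies, so they also apply to lower edges after a change of sign. We do not settle the question for every single $u$. For instance, a given dipole whose sign change reaches the boundary of its support does not satisfy (H2). We also do not expect \eqref{ids} to be sharp.

Sections \ref{single} and \ref{tails} contain the new part of the argument. Sections \ref{initial} and \ref{wegner} supply the two inputs of multiscale analysis, and section \ref{loc} completes the proofs. We write $\Lambda_L(x)$ for the cube of side $L$ centered at $x$, and $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$. Constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only on the model and the edge unless stated otherwise.

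\section{Single-Site Estimates at a Band Edge}\label{single}

\subsection{Solutions near one site}
Write $u=u_+-u_-$ with $u_\pm\geq0$ of disjoint supports, and put
\[
a(\phi)=\int|u||\phi|^2,\qquad O=\Omega_1\setminus\overline{\Omega_0}.
\]
Here $\phi$ is of class $H^2$ near $\supp u$, and $P=-\Delta+V$ with $V$ real. All estimates are uniform for $V$ in a bounded subset of $L^\infty$. The use of a large imaginary coupling together with a sign condition at the boundary is borrowed from the theory of transmission eigenvalues; compare \cite{Sy}.

\begin{lemma}\label{local}
\textup{(a)} For each $\eta>0$ there are real $v_1,\dots,v_q\in C_0^\infty(\Omega_1)$ such that $B\phi=(\int u\phi v_i)_{i\leq q}$ satisfies, for all $\lambda\in\R$,
\[
\int u_-|\phi|^2\leq\eta\big(a(\phi)+\|(P+i\lambda u)\phi\|_{\Omega_1}^2\big)+|B\phi|^2 .
\]
\textup{(b)} For some $\lambda>0$ the same inequality holds with $\eta=1/4$ and $B=0$.

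\noindent\textup{(c)} For some compact $K\subset O$, we have $\int u_-|\phi|^2\lesssim\|\phi\|_K^2+\|P\phi\|_{\Omega_1}^2$.
\end{lemma}

\begin{proof}
Let $\zeta\in C_0^\infty(\Omega_1)$ be real and equal to $1$ near $\overline{\Omega_0}$, and let $r=(P+i\lambda u)\phi$. The real part of $\la\zeta^2\phi,r\ra$ gives $\|\zeta\phi\|_{H^1}\lesssim\|\phi\|_{\Omega_1}+\|r\|_{\Omega_1}$, uniformly in $\lambda$. Since $u\neq0$ a.e.\ in $\Omega_1$, the functionals $w\mapsto\int uwv$, $v\in C_0^\infty(\Omega_1)$, separate the points of $L^2(\Omega_1)$. By Rellich's theorem, finitely many of them control $\|w\|$ up to $\eta\|w\|_{H^1}$ on $H^1_0(\Omega_1)$. Hence, for a suitable $B$,
\begin{equation}\label{ehr}
\|\phi\|_{\Omega_0}\leq\eta\big(\|\phi\|_{\Omega_1}+\|r\|_{\Omega_1}\big)+|B\phi| .
\end{equation}
Now $\|\phi\|_{\Omega_1}\leq\|\phi\|_{\Omega_0}+Ca(\phi)^{1/2}$, and $u_-$ vanishes outside $\Omega_0$. This gives (a) after adjusting $\eta$ and $B$.

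Testing $i\lambda u\phi=r-P\phi$ against $v_i$ gives $\lambda|B\phi|\leq C_B(\|\phi\|_{\Omega_1}+\|r\|_{\Omega_1})$. For large $\lambda$ we may therefore drop $B$ from \eqref{ehr} at the price of doubling $\eta$. This gives (b).

By compactness and unique continuation, $\|w\|\lesssim\|Pw\|$ for $w\in H^2$ supported in $\supp\zeta$. Apply this to $w=\zeta\phi$, and let $K\subset O$ be a compact neighborhood of $\supp\nabla\zeta$. Caccioppoli's inequality then gives (c).
\end{proof}

The next lemma is our substitute for monotonicity.

\begin{lemma}\label{rigid}
There are constants $n_0,C_0,c>0$ with the following property. Let $t_0,\dots,t_{n_0}\in[-1,1]$ have mutual distances at least $h\in(0,1]$. Suppose that for all $i,k$,
\[
a(\phi_i)=1,\qquad\|(P+t_iu)\phi_i\|_{\Omega_1}\leq\sigma,\qquad|\la\phi_i,u\phi_k\ra|\leq\sigma .
\]
Then $\sigma\geq ch^{C_0}$.
\end{lemma}

\begin{proof}
We may assume $0<\sigma\leq1$. For $y\in\C^{n_0+1}$, let $\Phi(y)=\sum y_i\phi_i$ and $\|y\|_a^2=a(\Phi(y))$. With $\Theta=\mathrm{diag}(t_i)$ and $r_i=(P+t_iu)\phi_i$,
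\begin{equation}\label{pencil}
(P+zu)\Phi(y)=u\Phi((z-\Theta)y)+\sum y_ir_i .
\end{equation}

\noindent
1. We claim that, if $n_0$ is large, some $y\neq0$ satisfies $\|y\|_a^2\leq100(n_0+1)\sigma|y|^2$. Suppose not. Then $\|\cdot\|_a$ is a Hilbert norm, and both $|\la\Phi(y),u\Phi(y)\ra|$ and $\|\sum y_ir_i\|_{\Omega_1}^2$ are at most $\|y\|_a^2/100$. In particular $\int u_-|\Phi(y)|^2\geq0.49\|y\|_a^2$.

Take $\lambda$ from Lemma \ref{local}(b). That inequality and \eqref{pencil} give $\|(i\lambda-\Theta)y\|_a\geq c_1\|y\|_a$ for all $y$. Lemma \ref{local}(a), with $\eta$ small, gives $\|(i\lambda-\Theta)y\|_a\geq2(\lambda+1)\|y\|_a$ on a subspace of codimension at most $q_1$. Neither $c_1>0$ nor $q_1$ depends on $n_0$. Multiplying the singular values, we obtain
\[
c_1^{q_1}\big(2(\lambda+1)\big)^{n_0+1-q_1}\leq|\det(i\lambda-\Theta)|\leq(\lambda+1)^{n_0+1}.
\]
This is false for large $n_0$, which we now fix.

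\noindent
2. Normalize $y$ from step 1 by $\max|y_i|=1$, and put $\Phi_k=\Phi(\Theta^ky)$. Since $u\geq c$ on $O$, the $\Phi_k$, $k\leq n_0$, are bounded in $L^2(O)$, and hence in $H^2_{\rm loc}(O)$. Let $\zeta_0=1_O$. Choose real $\zeta_1,\dots,\zeta_{n_0}\in C_0^\infty(O)$ with $\zeta_k=1$ on $\supp\zeta_{k+1}$ and $\zeta_{n_0}=1$ on $K$. Put $x_k=\|\zeta_k\Phi_k\|$, so that $x_0\lesssim\sigma^{1/2}$. By \eqref{pencil}, $u\Phi_{k+1}=-P\Phi_k+O(\sigma)$. Therefore
\[
x_{k+1}^2\lesssim\la\zeta_{k+1}^2\Phi_{k+1},u\Phi_{k+1}\ra
\lesssim|\la P(\zeta_{k+1}^2\Phi_{k+1}),\Phi_k\ra|+\sigma\lesssim x_k+\sigma .
\]
Thus $\|\Phi_k\|_K\lesssim\sigma^{\vartheta}$ for $k\leq n_0$, where $\vartheta=2^{-n_0-1}$. Lagrange interpolation gives $\|\phi_i\|_K\lesssim h^{-n_0}\sigma^\vartheta$ for an index with $|y_i|=1$. Finally, Lemma \ref{local}(c), applied to $P+t_iu$, gives
\[
1=\la\phi_i,u\phi_i\ra+2\int u_-|\phi_i|^2\lesssim\sigma+h^{-2n_0}\sigma^{2\vartheta}.\qedhere
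\]
\end{proof}

\subsection{The energy form}
After an affine change of the couplings, which modifies $V_0$ and rescales $u$, the density of $\mu$ is bounded below on $[-3,3]$. Let $H_{\omega,L}$ be the operator \eqref{model} on the torus $\R^d/L\Z^d$, with the sum running over $\Z^d/L\Z^d$. It is standard that $\sigma(H_{\omega,L})\subset\Sigma$ whenever all $\omega_j\in\supp\mu$; see for example \cite{KN1}.

Fix a large constant $R$ and a maximal $R$-separated set of sites, so that the corresponding $u_j$ have disjoint supports. Write $\mu$ as a mixture of the uniform law on $[-1,1]$ and another law. Let $D$ be the set of those separated sites at which the uniform component is selected. Until the proof of Theorem \ref{finite} we condition on $D$ and on the couplings outside $D$. Thus $\omega$ is uniform in the cube $[-1,1]^D$, and all constants are independent of $L$ and of the conditioning.

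Fix $B$, with values in $\R^q$ on real functions, from Lemma \ref{local}(a) with $\eta=1/4$. Let $a_j,B_j$ be the translates of $a,B$ to the site $j$. We put
\[
b_j(\phi)=|B_j\phi|^2\lesssim a_j(\phi),\qquad b_Z=\sum_{j\in Z}b_j .
\]
From now on, in this section and the next, functions are real. For $0<\eps\leq g$ and $\phi\in H^2$, define
\[
A_\omega=E_*+\eps-H_{\omega,L},\qquad Q_\omega(\phi)=\la\phi,A_\omega\phi\ra+\frac2g\|A_\omega\phi\|^2 .
\]
For every $\omega\in[-3,3]^D$ the spectrum of $A_\omega$ avoids $(-2g,\eps)$. Hence, uniformly in $\eps$,
\begin{equation}\label{pos}
Q_\omega(\phi)\asymp\la\phi,|A_\omega|\phi\ra+\|A_\omega\phi\|^2,\qquad
|\la\chi,A_\omega\phi\ra|^2\lesssim Q_\omega(\chi)Q_\omega(\phi).
\end{equation}

\begin{lemma}
For $\omega\in[-1,1]^D$ and $\tau\in[-2,2]^D$,
\begin{align}
Q_{\omega+\tau}(\phi)+\sum_j|\tau_j|\,|\la\phi,u_j\phi\ra|&\lesssim Q_\omega(\phi)+\sum_j\tau_j^2a_j(\phi),\label{wall}\\
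\sum_j\tau_j^2a_j(\phi)&\lesssim Q_\omega(\phi)+\sum_j\tau_j^2b_j(\phi).\label{rank}
\end{align}
\end{lemma}

\begin{proof}
Let $U=\sum\tau_ju_j$. Then $Q_{\omega+\tau}(\phi)+Q_{\omega-\tau}(\phi)=2Q_\omega(\phi)+\frac4g\|U\phi\|^2$, and both terms on the left are nonnegative. By \eqref{pos}, also $|\la\phi,U\phi\ra|\lesssim Q_\omega(\phi)+Q_{\omega+\tau}(\phi)$. Choosing the signs of the $\tau_j$ gives \eqref{wall}.

Lemma \ref{local}(a) gives $a_j(\phi)\lesssim|\la\phi,u_j\phi\ra|+\|A_\omega\phi\|^2_{\Omega_1+j}+b_j(\phi)$. Multiply by $\tau_j^2$ and sum. By \eqref{wall} with $\rho\tau_j^2$ in place of $\tau_j$, the first sum on the right is at most $C\rho^{-1}Q_\omega(\phi)+C\rho\sum\tau_j^2a_j(\phi)$. A small fixed $\rho$ gives \eqref{rank}.
\end{proof}

The \emph{softness} of a site $j\in D$ is $s_j(\omega)=\sup_{\phi\neq0}a_j(\phi)/Q_\omega(\phi)$.

\begin{lemma}\label{soft}
There is $\alpha>0$ such that, for all values of the other couplings and all $M\geq1$, the set $\{\omega_j\in[-1,1]:s_j(\omega)>M\}$ has measure at most $CM^{-\alpha}$.
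\end{lemma}

\begin{proof}
Index $A$ and $Q$ by the value of $\omega_j$. If the measure exceeds $2(n_0+1)h$, the set contains $h$-separated points $t_0,\dots,t_{n_0}$. Take $\phi_i$ with $a_j(\phi_i)=1$ and $Q_{t_i}(\phi_i)\leq1/M$. By \eqref{wall}, $Q_{t_k}(\phi_i)\lesssim1$. The choice $\tau_j=M^{-1/2}$ in \eqref{wall} gives $|\la\phi_i,u_j\phi_i\ra|\lesssim M^{-1/2}$. By \eqref{pos}, $\|A_{t_i}\phi_i\|\lesssim M^{-1/2}$ and
\[
|t_i-t_k|\,|\la\phi_i,u_j\phi_k\ra|=|\la A_{t_i}\phi_i,\phi_k\ra-\la\phi_i,A_{t_k}\phi_k\ra|\lesssim M^{-1/2}.
\]
Lemma \ref{rigid} now gives $h^{C_0+1}\lesssim M^{-1/2}$.
\end{proof}

To \emph{pin} a set $Z\subset D$, we add $W_Z=c_0\sum_{j\in Z}B_j^*B_j$ to $A_\omega$. The constant $c_0>0$ is fixed so that $\|W_Z\|\leq g/8$ for all $Z$. The spectrum of $A_\omega+W_Z$ avoids $(-g,\eps)$. Define $Q^Z_\omega$ like $Q_\omega$, with $A_\omega+W_Z$ in place of $A_\omega$. It satisfies the analogue of \eqref{pos}. Since $\|W_Z\phi\|^2\leq\frac g8c_0b_Z(\phi)$, expanding the two forms gives
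\begin{equation}\label{pin}
Q^Z_\omega\asymp Q_\omega+b_Z .
\end{equation}
Let $e_j$ denote the coordinate vectors of $\R^D$.

\begin{lemma}\label{move}
There is $C_1$ such that the following holds for large $M$. Let $\xi\in[-1,1]^D$ and $j\in D\setminus Z$, and suppose that $a_j\leq M^2Q^Z_\xi$. Let $f\in L^2$ vanish on $\supp u_j$, and put $\phi_t=(A_{\xi+te_j}+W_Z)^{-1}f$. Then there is $t\in M^{-C_1}\Z$, with $|t|\leq M^{-4}$ and $|\xi_j+t|\leq1$, such that
\[
a_j(\phi_t)\leq2a_j(\phi_0),\qquad|\la\phi_t,u_j\phi_t\ra|\geq M^{1-C_1}a_j(\phi_0).
\]
\end{lemma}

\begin{proof}
We may assume $a_j(\phi_0)=1$. Let $t,t'$ range over whichever of $\pm[0,M^{-4}]$ keeps $\xi_j+t$ in $[-1,1]$. By \eqref{wall} and \eqref{pin}, $a_j\lesssim M^2Q^Z_{\xi+te_j}$. The function $w=\phi_t-\phi_{t'}$ solves $(A_{\xi+te_j}+W_Z)w=(t-t')u_j\phi_{t'}$. Hence
\[
M^{-2}a_j(w)\lesssim|t-t'|\,a_j(w)^{1/2}a_j(\phi_{t'})^{1/2}+|t-t'|^2a_j(\phi_{t'}),
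\]
and so $a_j(w)^{1/2}\lesssim M^2|t-t'|a_j(\phi_{t'})^{1/2}$. It follows that $a_j(\phi_t)\in[\frac12,2]$, and that $\la\phi_t,u_j\phi_t\ra$ has Lipschitz constant $O(M^2)$.

Let $F(t)=\la f,\phi_t\ra$. The resolvent identity gives $F(t)-F(t')=(t-t')\la\phi_t,u_j\phi_{t'}\ra$. Thus every $|\la\phi_t,u_j\phi_{t'}\ra|$ is at most $\sup|F'|=\sup_t|\la\phi_t,u_j\phi_t\ra|$. On $\Omega_1+j$ we have $A_{\xi+te_j}\phi_t=0$. Lemma \ref{rigid} therefore shows that this supremum is at least $cM^{-4C_0}$. Take $C_1=4C_0+4$ and a grid point next to a maximizer.
\end{proof}

\section{Tails of the IDS at an Upper Edge}\label{tails}

The goal of this section is a finite-volume form of \eqref{ids}.

\begin{thm}\label{finite}
Assume (H1)--(H3), and let $\beta<3d/4$. For all large integers $L$,
\[
\P\{\dist(E_*,\sigma(H_{\omega,L}))\leq2L^{-1/10}\}\leq\exp(-(\log L)^\beta).
\]
\end{thm}

The idea is as follows. By \eqref{wall}, if $\phi$ has small energy, then $\la\phi,u_j\phi\ra$ is small at almost all the sites that carry $\phi$. By Lemma \ref{move}, a small shift of one coupling makes that site an exception. The shifted site can then be found in a short list determined by the new configuration. There are thus many more ways to leave a configuration with a low-energy state than to return to one, and such configurations must be rare. Counting of this kind is familiar from Peierls arguments and from entropy compression \cite{MT}.

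\subsection{The counting argument}
We use the following case of the matrix Bernstein inequality \cite[Theorem 1.4]{T}. If $Y_r$ are independent random $m\times m$ matrices with $0\leq Y_r\leq\rho$ and $\sum\E Y_r\leq1$, then $\|\sum(Y_r-\E Y_r)\|\leq\frac12$ with probability at least $1-2me^{-1/(10\rho)}$.

Suppose that $b_j\leq M\mathcal R$ for all $j$ in a set of at most $N$ sites, where $\mathcal R$ is a positive definite form, $N$ is large and $M\geq\log N$. Let $\mathbf b$ be a sum of independent random forms, each equal to $0$ or to one of these $b_j$. Apply the inequality in the scalar product $\E\mathbf b+40M(\log N)\mathcal R$, on the orthogonal complement of $\bigcap\ker B_j$. With probability at least $1-N^{-2}$, we get
\begin{equation}\label{bern}
\tfrac12\E\mathbf b-20M^2\mathcal R\leq\mathbf b\leq\tfrac32\E\mathbf b+20M^2\mathcal R .
\end{equation}

\begin{prop}\label{count}
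Put $C_*=3C_1+7$. Let $N$ be large, $M\geq\log N$, $\delta=M^{-C_*}$ and $n_*\geq\delta^{-2}$. Let $D'\subset D$ have at most $N$ elements, and fix the couplings outside $D'$. Let $S$ be the set of $\omega\in[-1,1]^{D'}$ for which there exist a function $\psi$, disjoint sets $X,J_1,\dots,J_I\subset D'$, and powers of two $1\leq\theta_1<\dots<\theta_I\leq2^N$ with $\theta_{i+1}\geq N\theta_i$, such that the following hold for every $i$. Here $n_i=|J_i|$, $n=\sum n_i$, and $X_i=\{j\in X:b_j(\psi)\leq2\theta_i\}$.
\begin{enumerate}
\item[(a)] $n_i\geq\delta^{-2}$, $n\geq n_*$, and $|X|\leq M^2\delta n$.
\item[(b)] $\theta_i\leq b_j(\psi)\leq2\theta_i$ for $j\in J_i$, and $Q_\omega(\psi)\leq\delta^2n_i\theta_i$.
\item[(c)] $b_j\leq M(Q_\omega+b_{X_i})$, as forms, for $j\in J_i$.
\end{enumerate}
Then $S$ is contained in an event of probability at most $e^{-\delta n_*}$.
\end{prop}

\begin{proof}
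Implied constants do not depend on $M$ or $N$. Put $\kappa=M^4\delta$, $h=M^{-4}$ and $J_{\leq i}=J_1\cup\dots\cup J_i$. In steps 1--4 we fix $\omega\in S$ and the associated data.

\smallskip\noindent
1. \emph{Pins.} Select each site of $J_{\leq I}$ independently with probability $\delta$. Apply \eqref{bern} for each $i$, with $\mathcal R=Q_\omega+b_{X_i}$, and use Chernoff's bound together with $\delta n_i\geq M^{C_*}$. We find a set $X'\subset J_{\leq I}$ such that, for all $i$,
\begin{equation}\label{gap}
|X'\cap J_i|\leq2\delta n_i,\qquad\delta\, b_{J_{\leq i}}\lesssim M^2(Q_\omega+b_{Z_i}),
\end{equation}
where $Z_i=X_i\cup(X'\cap J_{\leq i})$. For $j\in Z_I$, let $i(j)$ be the first $i$ with $j\in Z_i$. Let $y_j$ be a point of the lattice $(\theta_{i(j)}/qN)^{1/2}\Z^q$ nearest to $B_j\psi$. Then
\begin{equation}\label{round}
\sum_{j\in Z_i}|y_j-B_j\psi|^2\leq\theta_i .
\end{equation}
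We call $\mathfrak s=((n_i,\theta_i,Z_i)_i,(y_j)_j)$ the \emph{label} of $\omega$. We have $I\leq\delta^2n$ and $|Z_I|\leq2M^2\delta n$. Each index $i$ and each site of $Z_I$ contributes at most $N^C$ possibilities. So there are at most $\exp(CM^3\delta n)$ labels with a given $n$.

\smallskip\noindent
2. \emph{Lists.} The label alone determines, for every $\xi\in[-1,1]^{D'}$, the functions
\[
\phi_i(\xi)=(A_\xi+W_{Z_i})^{-1}f_i,\qquad f_i=c_0\sum_{j\in Z_i}B_j^*y_j .
\]
Write $\phi=\phi_i(\xi)$. If $Q_\xi(\phi)\leq\kappa n_i\theta_i$, define
\[
\mathcal L_i(\xi)=\{j\in D':a_j(\phi)\leq2M\theta_i,\ |\la\phi,u_j\phi\ra|\geq M^{-C_1}\theta_i\}.
\]
Otherwise, and also for $\xi$ outside the cube, let $\mathcal L_i(\xi)=\emptyset$. Apply \eqref{wall} with $\tau_j=cM^{-C_1-1}$ on this set and $\tau_j=0$ elsewhere. For small $c$ the quadratic term is absorbed, and we get
\begin{equation}\label{list}
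|\mathcal L_i(\xi)|\lesssim M^{2C_1+1}\kappa n_i .
\end{equation}

\smallskip\noindent
3. \emph{A random procedure.} Start from $\xi=\omega$. For $i=1,\dots,I$ in turn, perform $k_i=\lceil\kappa n_i\rceil\leq2\kappa n_i$ steps of the following kind. Draw $j$ uniformly from $J_i$, independently of the past. Suppose that $j$ has not been drawn before, and that $j\in\mathcal L_i(\xi+te_j)$ for some $t\in M^{-C_1}\Z$ with $|t|\leq h$. Then \emph{accept} the step, and replace $\xi$ by $\xi+te_j$, using the least such $t$. Otherwise leave $\xi$ unchanged. Let $k=\sum k_i$. We claim that, with probability at least $\frac12$, at least $k/2$ steps are accepted.

\smallskip\noindent
4. \emph{Proof of the claim.} Let $\mathbf b_i$ be the sum of the forms $b_j$ over all draws of stages $1,\dots,i$. Then $\E\mathbf b_i\leq2\kappa b_{J_{\leq i}}$. By \eqref{bern} and \eqref{gap}, with probability at least $1-1/N$,
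\begin{equation}\label{drawn}
\mathbf b_i\leq CM^6(Q_\omega+b_{Z_i})\qquad\text{for all }i .
\end{equation}
Consider a step of stage $i$, with current configuration $\xi$. Suppose that the sum over the draws made so far obeys the bound \eqref{drawn} for this $i$. By \eqref{wall} and \eqref{rank}, $Q_\omega\lesssim Q_\xi+h^2M^6(Q_\omega+b_{Z_i})$. Since $h^2M^6=M^{-2}$, it follows that
\begin{equation}\label{stable}
Q_\omega+b_{Z_i}\lesssim Q^{Z_i}_\xi .
\end{equation}
In particular, (c) and \eqref{rank} give $a_j\leq M^2Q_\xi^{Z_i}$ for $j\in J_i$.

Put $\mathcal E=h^2\kappa n_i\theta_i=M^{-4}\delta n_i\theta_i$, and note that $\theta_i\leq\delta^2n_i\theta_i\leq\mathcal E$. The separation of the $\theta_l$ gives $\sum_{l\leq i}k_l\theta_l\lesssim\kappa n_i\theta_i$. Hence (b), \eqref{wall} and \eqref{rank} give $Q_\xi(\psi)\lesssim\mathcal E$. Let $\phi=\phi_i(\xi)$ and $w=\phi-\psi$. Then
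\[
(A_\xi+W_{Z_i})w=c_0\sum_{j\in Z_i}B_j^*(y_j-B_j\psi)-A_\xi\psi .
\]
Insert this into the definition of $Q^{Z_i}_\xi(w)$, and use \eqref{pos}, \eqref{pin} and \eqref{round}. We find $Q^{Z_i}_\xi(w)\lesssim Q^{Z_i}_\xi(w)^{1/2}\mathcal E^{1/2}+\mathcal E$. Therefore
\begin{equation}\label{energy}
Q_\xi^{Z_i}(w)\lesssim\mathcal E,\qquad Q_\xi(\phi)\leq C\mathcal E\leq\kappa n_i\theta_i .
\end{equation}
The derivation of \eqref{energy} does not use \eqref{drawn}, so \eqref{energy} also holds after any shift $|t|\leq h$ made at the present step.

By \eqref{gap}, \eqref{stable} and \eqref{energy}, $b_{J_i}(w)\lesssim M^{-2}n_i\theta_i$. Then \eqref{rank} gives $\sum_{j\in J_i}a_j(\phi)\lesssim n_i\theta_i$. Consequently, all but $O(n_i/M)$ sites $j\in J_i$ lie outside $Z_i$, have not been drawn before, and satisfy
\[
b_j(w)\leq\theta_i/4,\qquad a_j(\phi)\leq M\theta_i .
\]
At such a site $a_j(\phi)\gtrsim b_j(\phi)\geq\theta_i/4$, and Lemma \ref{move} shows that the step is accepted. Thus the number of rejected steps, multiplied by the indicator of \eqref{drawn}, has expectation $O(k/M)$. Markov's inequality proves the claim.

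\smallskip\noindent
5. \emph{Counting.} A \emph{record} specifies which steps are accepted and, for each of them, a site of $D'$ and a shift $t\in M^{-C_1}\Z\cap[-h,h]$. Its weight is the product of the numbers $1/n_i$ over the accepted steps. Apply the shifts of a record successively to a configuration $\omega$. Call the record \emph{consistent} with $(\mathfrak s,\omega)$ if, after each shift of stage $i$, the shifted site belongs to $\mathcal L_i$ of the new configuration.

Let $F_{\mathfrak s}(\omega)$ be the total weight of the consistent records with at least $k/2$ accepted steps. This is a Borel function on the cube. The procedure produces only consistent records, each with probability at most its weight. Hence $F_{\mathfrak s}(\omega)\geq\frac12$ whenever $\omega\in S$ has label $\mathfrak s$.

For any function $G\geq0$, translation invariance of Lebesgue measure and \eqref{list} give
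\[
\int\sum_{j,t}\frac{1\{j\in\mathcal L_i(\xi+te_j)\}}{n_i}\,G(\xi+te_j)\,d\xi
\leq CM^{3C_1+1}\kappa\int G\,d\xi\leq\frac1M\int G\,d\xi ,
\]
where the integrals are over the cube. Use this once for each accepted step, and sum over the at most $2^k$ patterns of acceptance. We get $\E F_{\mathfrak s}\leq2^kM^{-k/2}\leq e^{-\kappa n}$. Summing over labels, we find that the event $\{\sum_{\mathfrak s}F_{\mathfrak s}\geq\frac12\}$, which contains $S$, has probability at most
\[
2\sum_{n\geq n_*}\exp\big(CM^3\delta n-M^4\delta n\big)\leq e^{-\delta n_*}.\qedhere
\]
\end{proof}

\subsection{Choice of the pinned set}
The sets $X_i$ in (c) depend on the unknown function $\psi$. We therefore need an estimate that holds for all orderings of the sites at once.

\begin{lemma}\label{det}
Let $D'\subset D$ have $N$ elements, let $0<\delta<1$, and let $\eps$ be small. Put $k_0=\lceil2\log_2\log(1/\eps)\rceil$. Outside an event of probability at most $k_0e^{-\delta N/k_0}$, the following holds. For every total order $\prec$ on $D'$ there is $X\subset D'$ with $|X|\leq3\delta N$ and
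\[
\sum_{j\in D'}\log(1+v_j)\leq CN,\qquad\text{where}\quad
v_j=\sup_{\phi\neq0}\frac{b_j(\phi)}{Q_\omega(\phi)+b_{\{l\in X:\,l\prec j\}}(\phi)} .
\]
\end{lemma}

\begin{proof}
1. Let $\Gamma_X$ be the Gram matrix of the components of the $B_j$, $j\in X$, in the scalar product dual to $Q_\omega$. Its nonzero eigenvalues are those of $b_X$ relative to $Q_\omega$, and they are at most $C/\eps$. Take successive Schur complements of $1+\Gamma_X$ in the order $\prec$. The block obtained at $j$ is the identity plus the Gram matrix of $B_j$ relative to $Q_\omega+b_{\{l\in X:\,l\prec j\}}$. Hence $\log\det(1+\Gamma_X)\geq\sum_{j\in X}\log(1+v_j)$.

Now let $X$ contain each site independently with probability $\delta$. Since $v_j$ is independent of the event $j\in X$,
\[
\delta\,\E_X\sum_{j\in D'}\log(1+v_j)\leq\E_X\log\det(1+\Gamma_X).
\]
The right side does not depend on $\prec$. By Markov's inequality, it suffices to bound it by $C\delta N$.

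\noindent
2. Fix $X$ and $M\geq1$. Go through $X$ in a fixed order. Whenever the current site has softness greater than $M$ in the current configuration, reset its coupling to $0$. Let $Y_M$ be the set of reset sites. The event $Y_M=\{j_1,\dots,j_m\}$ imposes $m$ softness conditions, and the $r$-th does not involve $\omega_{j_1},\dots,\omega_{j_{r-1}}$. Integrating over $\omega_{j_1},\omega_{j_2},\dots$ in this order, we see from Lemma \ref{soft} that its probability is at most $(CM^{-\alpha})^m$. Therefore
\begin{equation}\label{expmom}
\E_X\E_\omega M^{\alpha|Y_M|/2}\leq\E_X(1+CM^{-\alpha/2})^{|X|}\leq\exp(C\delta NM^{-\alpha/2}).
\end{equation}
By \eqref{wall} and \eqref{rank}, $b_j\lesssim M(Q_\omega+b_{Y_M})$ for every $j\in X$. On the kernel of $b_{Y_M}$, the trace of $b_X$ relative to $Q_\omega$ is thus $O(M|X|)$. So $\Gamma_X$ has at most $q|Y_M|+C|X|/M$ eigenvalues above $M^2$.

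\noindent
3. Take $M_k=\exp(2^k)$ for $0\leq k<k_0$. Step 2 gives
\[
\log\det(1+\Gamma_X)\lesssim|X|+\sum_{k<k_0}2^k|Y_{M_k}| .
\]
By \eqref{expmom} and the inequalities of Jensen and Markov, outside an event of probability $e^{-\delta N/k_0}$ we have $\frac\alpha22^k\E_X|Y_{M_k}|\leq C\delta NM_k^{-\alpha/2}+\delta N/k_0$. Summing over $k$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}
We need the unique continuation principle of Bourgain and Kenig \cite{BKe}, in the following special case of \cite[Theorem 3.2]{BKl}. Fix a small $\rho>0$ and a bound on $\|V\|_\infty$. Let $r$ be large, let $\psi\in H^2(B(x,8r))$ be real with $\|\psi\|_{B(x,8r)}\leq r^d\|\psi\|_{\Lambda_1(x)}$, and let $r/8\leq|y-x|\leq r$. Then
\begin{equation}\label{ucp}
r^{-Cr^{4/3}}\|\psi\|^2_{\Lambda_1(x)}\leq\|\psi\|^2_{B(y,\rho)}+\|(-\Delta+V)\psi\|^2_{B(x,8r)} .
\end{equation}
We apply it to balls $B(y,\rho)\subset O+j$, on which $u_j\geq c$. As in \cite{ST}, the essential point is that $d>4/3$.

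We may assume $\beta>1$. Choose $\nu$ with $\beta<d\nu<3d/4$, and put
\[
\eps=2L^{-1/10},\qquad T=\frac{\log(1/\eps)}{8C_*}\asymp\log L,\qquad r=T^\nu .
\]
Then $r^{-Cr^{4/3}}=e^{-o(T)}$. Let $D_x=\{j\in D:r/4\leq|j-x|\leq r/2\}$. By Chernoff's bound, $|D_x|\asymp r^d$ for all sites $x$, except with probability $L^de^{-cr^d}$. We condition on such a set $D$ and on the couplings outside it. There are two cases.

\smallskip\noindent
\emph{Case 1: there is $\psi$ with $\max_x\|\psi\|_{\Lambda_1(x)}=1$ and $Q_\omega(\psi)\leq e^{-T}$.}
Fix the site $x$ at which the maximum is attained, at the cost of a factor $L^d$. Take $D'=D_x$, $N=|D_x|$, $M=\log N$ and $\delta=M^{-C_*}$. By \eqref{pos} and \eqref{ucp}, $a_j(\psi)\geq e^{-T/4}$ for $j\in D'$. By \eqref{rank}, $e^{-T/3}\leq b_j(\psi)\leq C$. After multiplying $\psi$ by $e^{T/6}$, we have $1\leq b_j(\psi)\leq e^T$ on $D'$, and $Q_\omega(\psi)\leq1$.

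Discard the exceptional event of Lemma \ref{det}, and apply that lemma with $D'$ ordered by increasing $b_j(\psi)$. All but $o(N)$ sites lie outside $X$ and have $v_j\leq M$. Sort these sites into the $O(T)$ classes $2^l\leq b_j(\psi)<2^{l+1}$. The classes with fewer than $\delta^{-2}$ elements contain $O(T\delta^{-2})=o(N)$ sites in all, and we drop them. Of the others, keep those for which $l$ lies in the most populated residue class modulo $\lceil\log_2N\rceil$. They form sets $J_i$, with $\theta_i$ the corresponding $2^l$, that satisfy (a)--(c) with $n_*=N/(4\log N)$.

Since $N\asymp T^{d\nu}$, Lemma \ref{det} and Proposition \ref{count} show that Case 1 has probability at most $L^d\exp(-T^{d\nu}/(\log T)^C)$.

\smallskip\noindent
\emph{Case 2: Case 1 fails, and $H_{\omega,L}$ has an eigenvalue within $\eps$ of $E_*$.}
Now $b_j\lesssim e^TQ_\omega$ for all $j\in D$. A normalized eigenfunction $\psi$ has $Q_\omega(\psi)\lesssim\eps$, so $b_j(\psi)\lesssim\eps e^T$.

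As in \cite{RV}, the cubes $\Lambda_1(x)$ with $\|\psi\|_{B(x,8r)}>r^d\|\psi\|_{\Lambda_1(x)}$ carry only $O(r^{-d})$ of the mass of $\psi$. Apply \eqref{ucp}, with the eigenvalue included in $V$, to each of the other cubes and one site of $D_x$. Summing gives $\sum_{j\in D}a_j(\psi)\geq e^{-T/4}$. By \eqref{rank}, $b_D(\psi)\geq e^{-T/3}$.

The sites with $b_j(\psi)<e^{-T}L^{-d}$ contribute at most $e^{-T}$, and the rest form $O(T)$ dyadic classes. Hence one class $J_1=\{j:\theta\leq b_j(\psi)<2\theta\}$ satisfies $|J_1|\theta\geq e^{-T}$. As $\theta\lesssim\eps e^T$, we get $|J_1|\geq\eps^{-1/2}$.

Take $D'=D$, $N=L^d$ and $M=e^{2T}$, so that $\delta=\eps^{1/4}$. The function $\theta^{-1/2}\psi$ satisfies (a)--(c) with $I=1$, $\theta_1=1$, $X=\emptyset$ and $n_*=\eps^{-1/2}$. Thus Case 2 has probability at most $\exp(-\eps^{-1/4})$.

\smallskip
Since $d\nu>\beta>1$, the sum of the three probabilities is at most $\exp(-(\log L)^\beta)$ for large $L$. \qed

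\section{Initial Estimate for the Local Resolvent}\label{initial}

Suppose that $\dist(E,\sigma(H_{\omega,L}))\geq\frac12L^{-1/10}$. The Combes--Thomas estimate on the torus (see \cite{St}) gives
\begin{equation}\label{ct}
\|1_{\Lambda_1(x)}(H_{\omega,L}-E)^{-1}1_{\Lambda_1(y)}\|\leq CL^{1/10}\exp\big(-cL^{-1/10}\dist(x,y)\big).
\end{equation}
Identify the torus with $\Lambda_L(x)$. Apply the resolvent to $(H_\omega-E)\zeta\phi$, where $\zeta$ is a cutoff equal to $1$ on $\Lambda_{L/4}(x)$ and supported in $\Lambda_{L/2}(x)$. For large $L$ and all $\phi\in H^2(\Lambda_L(x))$, we obtain
\begin{equation}\label{init}
\|\phi\|_{\Lambda_1(x)}\leq L\|(H_\omega-E)\phi\|_{\Lambda_L(x)}+e^{-\sqrt L}\|\phi\|_{\Lambda_L(x)} .
\end{equation}

\begin{proof}[Proof of \eqref{ids}]
Let $\Pi$ be the spectral projection on $[E_*-L^{-1/10},E_*+L^{-1/10}]$ of the Dirichlet restriction of $H_\omega$ to a much larger cube. The traces of $1_{\Lambda_1(x)}\Pi$ are uniformly bounded. Suppose that $\Lambda_L(x)$ lies in the large cube and that the event of Theorem \ref{finite} does not occur for it. Then \eqref{init}, applied to each eigenfunction, bounds this trace by $CL^de^{-2\sqrt L}$. Sum over $x$, take expectations, and let the large cube grow. We get
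\[
\mathcal N(E_*)-\mathcal N(E_*-L^{-1/10})\leq C\exp(-(\log L)^\beta)+CL^de^{-2\sqrt L}.
\]
As $\beta<3d/4$ is arbitrary, \eqref{ids} follows.
\end{proof}

For localization we need only finitely many scales. Put $\gamma=8d+12$. Given $p\geq4\gamma d$ and an integer $\ell_1$, consider the condition
\begin{equation}\label{crit}
\P\{\dist(E_*,\sigma(H_{\omega,L}))\leq L^{-1/10}\}\leq L^{-p}\qquad\text{for }\ell_1\leq L\leq(2\ell_1)^\gamma ,
\end{equation}
and the interval $I=\{E:|E-E_*|<\frac12(2\ell_1)^{-\gamma/10}\}$.

\section{A Wegner Estimate near the Edge}\label{wegner}

The interval $I$ may meet $\sigma(H_0)$, so the Wegner estimate of \cite{HK} is not available. We use instead Bourgain's method \cite{B}, based on Cartan's lemma; see also \cite{Kr}. These papers treat lattice operators, so we give the continuum proof. Hypothesis (H2) is not used in this section.

\begin{thm}\label{weg}
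Assume (H1) and (H3), and let $u$ be bounded with compact support. There is $\ell_0$, depending only on $p,d,\mu$ and on bounds for $|E_*|$, $\|V_0\|_\infty$, $\|u\|_\infty$ and $\supp u$, with the following property. If \eqref{crit} holds with $\ell_1\geq\ell_0$, then
\[
\P\{\dist(E,\sigma(H_{\omega,L}))\leq e^{-L^{1/4}}\}\leq L^{-p}\qquad\text{for all }E\in I,\ L\geq\ell_1 .
\]
\end{thm}

\begin{proof}
Fix $E\in I$. Call $\Lambda_\ell(x)$ \emph{good} if, for all $\phi\in H^2(\Lambda_\ell(x))$,
\begin{equation}\label{good}
\|\phi\|_{\Lambda_1(x)}\leq e^{\ell^{1/4}}\|(H_\omega-E)\phi\|_{\Lambda_\ell(x)}+\ell^{-d}\|\phi\|_{\Lambda_\ell(x)} .
\end{equation}
This depends only on the $\omega_j$ with $|j-x|_\infty\leq\ell$. We prove by induction both the theorem and the statement that $\Lambda_L(0)$ is good with probability at least $1-L^{-p}$. For $L\leq(2\ell_1)^\gamma$, both follow from \eqref{crit} and \eqref{init}. For larger $L$, put $\ell=\lfloor L^{1/\gamma}\rfloor$ and work on the torus of side $L$.

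\noindent
1. Call a configuration \emph{regular} if all its $\ell$-cubes are good. This has probability at least $\frac12$. Squaring and summing \eqref{good} shows that then $\|(H_{\omega,L}-E)^{-1}\|\leq e^{\sqrt\ell}$.

Partition the sites into boxes with sides between $\ell$ and $2\ell$, and let $\omega'$ be an independent copy of $\omega$. A \emph{hybrid} is a configuration that equals $\omega$ or $\omega'$ on each box. Call $x$ \emph{fragile} if $\Lambda_\ell(x)$ fails to be good for some hybrid. This has probability at most $C\ell^{-p}$, and sites more than $2\ell$ apart are independent. The probability that there are more than $5\gamma$ fragile sites with mutual distances above $2\ell$ is at most $(CL^d\ell^{-p})^{5\gamma+1}\leq L^{-2p}$. By Fubini's theorem, we can fix a regular $\omega'$ for which this event has probability at most $2L^{-2p}$ in $\omega$.

Outside this event, the fragile sites lie within $2\ell$ of at most $5\gamma$ points. Let $\mathcal W$ be the union of the boxes within $3\ell$ of these points. The hybrid $\omega^{\mathcal W}$ that takes the values $\omega'$ exactly on $\mathcal W$ is regular. We have $|\mathcal W|\leq C\ell^d$, and there are at most $L^C$ possible sets $\mathcal W$.

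\noindent
2. Fix such a set $\mathcal W$, and fix couplings outside it for which $\omega^{\mathcal W}$ is regular. Let $G$ be the resolvent of this hybrid at $E$. Put $U(z)=\sum_{j\in\mathcal W}z_ju_j$, and let $R_0$ be the diameter of $\supp\mu$. Let $\mathcal W_0$ be the union of the unit cubes that meet the supports of these $u_j$, and let $\mathcal W_m$ be its $m$-neighborhood in the maximum norm.

Suppose that $\phi=Gf$ has mean zero on every cube of a fine fixed grid in $\mathcal W_\ell$. The inequalities of Poincar\'e and Caccioppoli give
\[
\|\phi\|_{\mathcal W_m}\leq\eta\big(\|\phi\|_{\mathcal W_{m+1}}+\|f\|\big),\qquad m<\ell,
\]
where $\eta$ is as small as we wish if the grid is fine enough. Iteration yields $\|\phi\|_{\mathcal W_0}\leq3\eta\|f\|$. Hence there is an orthogonal projection $\Pi$, of rank $O(\ell^d)$, such that $S(z)=U(z)G(1-\Pi)$ has norm at most $\frac12$ for complex $z$ with $|z|_\infty\leq10R_0$. Write
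\[
1+U(z)G=(1+S(z))(1+\mathcal K(z)),\qquad\mathcal K(z)=(1+S(z))^{-1}U(z)G\Pi .
\]
The function $F(z)=\det(1+\mathcal K(z))$ is analytic, with $F(0)=1$ and $|F|\leq e^{\ell^{d+1}}$. For $z=(\omega_j-\omega'_j)_{j\in\mathcal W}$, Cramer's rule gives $\|(H_{\omega,L}-E)^{-1}\|\leq e^{2\ell^{d+1}}/|F(z)|$.

Cartan's lemma \cite[Lecture 11]{Le} implies the following. If $f$ is analytic for $|t|\leq10$, with $f(0)=1$ and $|f|\leq e^m$, then $\{t\in[0,1]:|f(t)|\leq e^{-y}\}$ has measure at most $Ce^{-cy/m}$. Apply this along each ray from $0$ in $[-R_0,R_0]^{\mathcal W}$, and use the bound on the density of $\mu$. Since $L^{1/4}\geq\ell^{2d+3}$, the conditional probability that $|F|\leq e^{-L^{1/4}/4}$ is at most $\exp(C\ell^d-c\ell^{d+2})$. Summing over $\mathcal W$, we conclude that, with probability at least $1-L^{-p}$, the conclusion of step 1 holds and
\begin{equation}\label{res}
\|(H_{\omega,L}-E)^{-1}\|\leq e^{L^{1/4}/2}.
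\end{equation}

\noindent
3. It remains to see that $\Lambda_L(0)$ is then good. Choose $\rho\in[L/8,L/5]$ such that no fragile site lies within $cL$ of the surface $|x|_\infty=\rho$. For $x$ near this surface we can iterate \eqref{good} at least $c'L/\ell$ times, which gives
\[
\|\phi\|_{\Lambda_1(x)}\leq2e^{\ell^{1/4}}\|(H_\omega-E)\phi\|_{\Lambda_L(0)}+2^{-c'L/\ell}\|\phi\|_{\Lambda_L(0)} .
\]
Cut $\phi$ off at the surface, bound the commutator by Caccioppoli's inequality, and apply \eqref{res}. This gives \eqref{good} at scale $L$.
\end{proof}

\section{Proofs of the Localization Theorems}\label{loc}

\subsection{Multiscale analysis}
We use the variable-energy multiscale analysis in the form of \cite[Corollary 2.2, Theorem 3.1, Corollary 3.2]{DS} and \cite[Chapter 3]{St}. For Schr\"odinger operators with bounded stationary potentials, whose local Hamiltonians are independent on disjoint cubes, it states the following. Let $0<\Theta<\frac12$, $2\Theta<\beta'<1$ and $p>d$. Assume that, on a bounded open interval $I$:
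\begin{enumerate}
\item[(i)] $\P\{\dist(E,\sigma(H_{\omega,L}))\leq e^{-L^\Theta}\}\leq L^{-p}$ for all $E\in I$ and $L\geq L_1$;
\item[(ii)] with probability at least $1-L_1^{-p}$, for all $E\in I$, the resolvent of $H_{\omega,L_1}$ between $\Lambda_{L_1/3}$ and $\Lambda_{L_1}\setminus\Lambda_{L_1-2}$ has norm at most $\exp(-L_1^{\beta'})$.
\end{enumerate}
Here $L_1$ is an odd multiple of $3$ that exceeds a threshold depending only on $d$, the exponents, and bounds for the potential and the energy. Then the spectrum in $I$ is almost surely pure point with exponentially decaying eigenfunctions, and the moment bound of section \ref{intro} holds on compact subintervals of $I$ for $m<(p-d)/4$.

Our periodic operators are independent on disjoint cubes. They agree with $H_\omega$ except within a fixed distance of the boundary. Dividing all lengths by a fixed odd integer makes this distance less than $\frac14$, so the geometric resolvent inequality holds in its usual form.

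Take $\Theta=\frac13$ and $\beta'=\frac45$. If \eqref{crit} holds with $\ell_1$ large, then Theorem \ref{weg} gives (i), and \eqref{ct} gives (ii) at a scale comparable to $\ell_1$. Thus \eqref{crit} implies localization near $E_*$, with moments $m<(p-d)/4$, as soon as $\ell_1$ exceeds a threshold with the same dependence as $\ell_0$.

\subsection{Proof of Theorem \ref{main}}
Since $3d/4>1$, Theorem \ref{finite} gives \eqref{crit} for every $p$ and all large $\ell_1$. Hence $H_\omega$ is localized at $E_*$. The bound \eqref{ids} was proved in section \ref{initial}. \qed

\subsection{Proof of Theorem \ref{generic}}
The potentials satisfying (H2) are dense in $C_0(\mathcal B)$. Indeed, let $u$ have compact support in $\mathcal B$, and let $w\in C_0(\mathcal B)$ be positive on $\mathcal B$. For all but countably many $\eta>0$, the zero set of $u+\eta w$ in $\mathcal B$ is null, and then $u+\eta w$ satisfies (H2).

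For rational $e$, let $\mathcal U_e$ be the set of $u$ with $e\notin\Sigma(u)$ and $e>\inf\Sigma(u)$. Let $E_e(u)$ be the largest point of $\Sigma(u)$ below $e$. Both $\Sigma(u)$ and $\sigma(H_{\omega,L})$ are Lipschitz in $u$ for the Hausdorff distance, uniformly in $\omega$ and $L$. So $\mathcal U_e$ is open and $E_e$ is continuous on it.

Let $u\in\mathcal U_e$ satisfy (H2), and let $p\geq4\gamma d$ be an integer. By Theorem \ref{finite}, for all large $\ell_1$, condition \eqref{crit} holds at $E_e(u)$ with $2L^{-1/10}$ in place of $L^{-1/10}$. Fix such an $\ell_1$, above the threshold for a neighborhood of $u$. Only finitely many scales occur, so \eqref{crit} holds at $E_e(u')$ for all $u'$ close to $u$.

Therefore the set of $u\in\mathcal U_e$ for which localization near $E_e(u)$, with moments $m<(p-d)/4$, fails is nowhere dense. Every upper edge is of the form $E_e(u)$. Taking the union over $e$ and $p$ and applying Baire's theorem completes the proof. \qed

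\section{Examples: Edges that Do Not Move with the Disorder}\label{examples}

Up to an overall sign, (H2) holds for every continuous radial $u$ whose support is a ball and which vanishes there on only finitely many spheres. A repulsive core surrounded by an attractive shell is one example. We now show that it also allows edges that are insensitive to the extreme values of the couplings.

Let $V_0$ be smooth, and let $(E_-,E_+)$ be a gap of $H_0$. Assume that $E_-$ is attained by a single Floquet eigenvalue, at a single quasimomentum $k_0$, as a nondegenerate maximum. Sums of one-dimensional operators with a wide first gap have this property. Let $\psi_0$ be the corresponding Bloch function. Fix a ball $\mathcal B\Subset\Lambda_1(0)$, and write $\|\cdot\|_{-s}$ for the norm of $H^{-s}(\R^d)$.

\begin{prop}\label{still}
There is $\eta>0$ with the following property. Suppose that $\supp u\subset\overline{\mathcal B}$, that $0\in\supp\mu$, that $|\omega_0|\,\|u\|_\infty\leq\eta$ almost surely, and that
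\begin{equation}\label{osc}
\int u|\psi_0|^2=0,\qquad\|u\psi_0\|_{-2}\leq\eta\|u\psi_0\|_{-1}.
\end{equation}
Then $E_-$ is an upper edge of $\Sigma$.
\end{prop}

\begin{proof}
Let $P_\pm$ be the spectral projections of $H_0$ above and below the gap, and let $V=H_\omega-H_0$. For $\phi=P_-\phi$, put $\mathfrak q=\la\phi,(E_--H_0)\phi\ra$. Near $k_0$, the top Bloch function is $\psi_0+O(|k-k_0|)$ in $H^2(\Lambda_1(0))$, while its eigenvalue is at most $E_--c|k-k_0|^2$. By Parseval's identity for the Floquet transform, we can therefore write $\phi=\alpha_j\psi_0+r_j$ on $\Lambda_1(j)$, with $\sum_j\|r_j\|^2_{H^2(\Lambda_1(j))}\lesssim\mathfrak q$.

Let $w=\sum\omega_j\alpha_ju_j\psi_0$. The supports of the $u_j$ are separated, so \eqref{osc} gives
\[
\|P_-w\|\lesssim\|w\|_{-2}\lesssim\eta\|w\|_{-1},\qquad\|V\phi-w\|^2\lesssim\eta^2\mathfrak q,
\]
and $|\la\phi,V\phi\ra|\lesssim\eta(\mathfrak q+\|w\|_{-1}^2)$. Let $E_-<E<\frac12(E_-+E_+)$. The Feshbach operator of $E-H_\omega$ on the range of $P_-$ is
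\[
P_-(E-H_0-V)P_-+P_-VP_+\big(P_+(H_\omega-E)P_+\big)^{-1}P_+VP_- .
\]
Its form is at least $(E-E_-)\|\phi\|^2+\mathfrak q-\la\phi,V\phi\ra+c\|P_+V\phi\|_{-1}^2$. For small $\eta$, the estimates above show that this is at least $(E-E_-)\|\phi\|^2$. Hence $E\notin\Sigma$. Finally, $E_-\in\sigma(H_0)\subset\Sigma$.
\end{proof}

Condition \eqref{osc} is compatible with (H2). Let $\mathcal B'\Subset\mathcal B$ be a concentric ball, and let $0\leq\zeta\in C_0^\infty(\mathcal B')$ be nonzero. Put
\[
u=\zeta\,(\sin nx_1-c_n)+s\,(1_{\mathcal B}-c'1_{\mathcal B'}),
\]
where $c_n$ and $c'>1$ make each of the two terms orthogonal to $|\psi_0|^2$. Then $c_n=O(n^{-\infty})$, and the first term multiplied by $\psi_0$ has $H^{-1}$ and $H^{-2}$ norms of orders $n^{-1}$ and $n^{-2}$. For large $n$ and all small $s>0$ outside a countable set, $u$ satisfies both \eqref{osc} and (H2).

Now let the $\omega_j$ be uniform on $[-\lambda,\lambda]$. For all small $\lambda>0$ the edge stays exactly at $E_-$, and the analogue of the first-order matrix of \cite{GHK} is zero. Theorem \ref{main} nevertheless gives localized spectrum just below $E_-$, inside the unperturbed band.

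\end{document}
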